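\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mean}{\mathop{\mathsf{m}}\nolimits}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\newtheorem{introtheorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hypo}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{introremark}[introtheorem]{Remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The sharp threshold in Kazhdan's theorem]
{The sharp threshold in the stability problem\\ for representations of amenable groups}
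\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 43A07, 47A55; Secondary 39B82, 46L10}
\keywords{Ulam stability, approximate representation, near inclusion,
polar decomposition, numerical range}

\begin{abstract}
Kazhdan's theorem says that a unitary $\eps$-representation of an
amenable group is close to a representation if $\eps$ is small. We
find the exact range of $\eps$ for which this is true. For
$\eps<\sqrt{2-\sqrt2}$ there is a representation within distance
$2\eps/(2-\eps^2)$. For every $\eps>\sqrt{2-\sqrt2}$ some
$\eps$-representation of a finite group lies at the maximal distance
$2$ from all representations. The same method raises the constant in
Christensen's near inclusion theorem from $1/100$ to $1/\sqrt2$.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that $\Gamma$ is a group and that a map $\phi$ from $\Gamma$
to the unitary operators on a Hilbert space $\fH$ satisfies
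\begin{equation}\label{defect}
\|\phi(gh)-\phi(g)\phi(h)\|\le\eps\quad\text{for all } g,h\in\Gamma.
\end{equation}
Such a map is called an \emph{$\eps$-representation}. Ulam's stability
problem \cite{Ulam} asks in this setting whether the distance
\begin{equation*}
D(\phi)=\inf_\rho\,\sup_{g\in\Gamma}\|\phi(g)-\rho(g)\|
\end{equation*}
to the set of unitary representations $\rho$ of $\Gamma$ on $\fH$ is
small when $\eps$ is small. Kazhdan \cite{Kazhdan} proved that it is
if $\Gamma$ is amenable, with bounds that depend neither on $\Gamma$
nor on $\fH$.

Let $F(\eps)$ be the supremum of $D(\phi)$ over all
$\eps$-representations of all discrete amenable groups. Two unitary
operators are never more than $2$ apart, so $F(\eps)=2$ means that
\eqref{defect} gives no bound at all. This leads to two questions.

$(i)$ Up to which value of $\eps$ does one have $F(\eps)<2$?

$(ii)$ How large is $F(\eps)$ below this threshold?

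Only sufficient conditions appear to be known. Kazhdan's argument
gives $F(\eps)\le2\eps$ for $\eps<1/200$. Burger, Ozawa, and Thom
\cite{BOT}, following Shtern \cite{Shtern}, obtain
$F(\eps)\le\eps+120\eps^2$ for $\eps<1/10$. Compact groups had been
treated earlier by de la Harpe and Karoubi \cite{HK} and by Grove,
Karcher, and Ruh \cite{GKR}. The latter authors allow a defect
$q\le\pi/6$ in a suitably normalized bi-invariant metric on a compact
Lie group and find a homomorphism within $1.36\,q$. We know of no
earlier determination of the threshold in $(i)$, nor of a conjectured
value.

The following theorem answers $(i)$ completely. Put
\begin{equation*}
\eps_*=\sqrt{2-\sqrt2}=2\sin\frac\pi8=0.7653\ldots
\end{equation*}

\begin{introtheorem}\label{Th1}
Let $\phi$ be an $\eps$-representation of an amenable group $\Gamma$
on $\fH$ with $\eps<\eps_*$. Then there is a unitary representation
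$\rho$ of $\Gamma$ on $\fH$, with values in the von Neumann algebra
generated by $\phi(\Gamma)$, such that
\begin{equation}\label{main}
\|\rho(g)-\phi(g)\|\le\frac{2\eps}{2-\eps^2}\quad\text{for all }g\in\Gamma.
\end{equation}
The constant $\eps_*$ is optimal. There is an $\eps_*$-representation
$\phi$ of a locally finite group with $D(\phi)\ge\sqrt2$, and for
every $\eps>\eps_*$ there is a finite-dimensional
$\eps$-representation $\phi$ of a finite group with $D(\phi)=2$.
\end{introtheorem}

Thus $F$ stays below $\sqrt2\,\eps_*<1.09$ on $[0,\eps_*)$ and equals
$2$ to the right of $\eps_*$. By Example \ref{exZ} one also has
$F(\eps)\ge\eps$, so that \eqref{main} answers $(ii)$ up to an error
of order $\eps^3$.

A closely related problem concerns von Neumann algebras $\cM$ and
$\cN$ on $\fH$, both containing the identity. One writes
$\cM\subset_\gamma\cN$ if $\dist(x,\cN)\le\gamma\|x\|$ for all
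$x\in\cM$. This holds trivially for $\gamma=1$. The study of such
perturbations goes back to Kadison and Kastler \cite{KK}. Christensen
\cite{Ch80} proved that if $\cM$ is injective and $\gamma<1/100$,
then $w\cM w^*\subset\cN$ for a unitary $w$ with
$\|w-I\|\le150\gamma$. If $\cN$ is injective too, his constants are
$1/8$ and $12$. For hyperfinite $\cM$ and arbitrary $\cN$, Ranard,
Walter, and Witteveen \cite{RWW} obtained $1/64$ and $12$.

\begin{introtheorem}\label{Th2}
Let $\cM$ and $\cN$ be von Neumann algebras on $\fH$. Assume that
$\cM$ is generated by an amenable group $\Gamma$ of unitary operators
and that
\begin{equation}\label{near}
\sup_{g\in\Gamma}\dist(g,\cN)\le\gamma<\frac1{\sqrt2}.
\end{equation}
Then there is a unitary $w\in(\cM\cup\cN)''$ such that
\begin{equation*}
w\cM w^*\subset\cN\quad\text{and}\quad\|w-I\|\le2\gamma.
\end{equation*}
For $\gamma=1/\sqrt2$ there may be no unitary $w$ with
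$w\cM w^*\subset\cN$.
\end{introtheorem}

\begin{introremark}\label{RemInj}
An injective von Neumann algebra with separable predual is generated
by an increasing sequence of unital finite-dimensional
$*$-subalgebras (see \cite{Connes} and \cite[Chapter XVI]{Tak}).
Choose matrix units in these subalgebras so that each unit is a sum of
units of the next subalgebra. The signed permutation matrices then
form a locally finite, hence amenable, generating group. So for such
$\cM$ and arbitrary $\cN$, Theorem \ref{Th2} gives Christensen's
theorem with the constants $1/\sqrt2$ and $2$.
\end{introremark}

Both proofs rest on an idea of Motovilov and Selin \cite{MS}. They
showed that accretivity passes from an operator to the unitary factor
in its polar decomposition. Consequently, for an involution $J$ and a
self-adjoint operator $T$, the angle between $J$ and $\sign T$ is
controlled by a sector containing the numerical range of $JT$. In
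\cite{MS} the operator $T$ is a polynomial in a perturbed
self-adjoint operator, and the outcome is a pair of sharp bounds for
spectral subspaces. We take for $T$ the mean of an orbit of
involutions. Sectors are convex, so the averaging costs nothing, and
we arrive at the following statement.

\begin{introtheorem}\label{Th4}
Let $\pi$ be a unitary representation of an amenable group $\Gamma$
on a Hilbert space $\fK$. Let $P$ and $P_0$ be orthogonal projections
on $\fK$ such that
\begin{equation*}
\|\pi(g)^*P\pi(g)-P_0\|\le\gamma<\frac1{\sqrt2}\quad\text{for all }g\in\Gamma.
\end{equation*}
Let $Q$ be the average of $\pi(g)^*P\pi(g)$ with respect to a
right-invariant mean. Then $1/2\notin\spec(Q)$. The spectral
projection $P'$ of $Q$ for the interval $(1/2,1]$ commutes with
$\pi(\Gamma)$ and satisfies $\|P'-P_0\|\le\gamma$.
\end{introtheorem}

The general scheme of dilating, averaging a projection, and cutting
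the spectrum of the average is not new. It is due to Christensen
\cite{Ch77}, and related arguments for approximate representations
appear in \cite{GH,DOT}. What we add to it is the use of numerical
ranges, which makes the scheme work up to the exact threshold, and
the examples that locate this threshold. The examples are polar
factors of compressed spin representations. Polar factors of
compressions were used by Moore and Russell \cite{MR} to build maps
that are nearly multiplicative on average.

Section \ref{SPrel} collects the facts on angles and polar factors
that we need, including the lemma from \cite{MS}. Theorem \ref{Th4}
is proved in Section \ref{SMean}. Sections \ref{SKaz} and \ref{SNear}
are devoted to Theorems \ref{Th1} and \ref{Th2}, respectively.
Section \ref{SNear} also contains a corollary on unitary equivalence
of close von Neumann algebras.

All operators below are bounded, and inner products are linear in the
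second argument. We write $\re T=(T+T^*)/2$ and
$\Num(T)=\{\langle x,Tx\rangle\mid\|x\|=1\}$. An \emph{involution} is
a self-adjoint unitary operator. For $0\le\theta<\pi/2$ we use the
closed convex sets
\begin{equation*}
\Sigma_\theta=\{z\in\mathbb C\mid \re z\ge|z|\cos\theta\},\qquad
\cS_\theta=\{z\in\mathbb C\mid \re z\ge\cos\theta,\ |z|\le1\}.
\end{equation*}
The segment $\cS_\theta$ is contained in the sector $\Sigma_\theta$.

\section{Angles and polar factors}\label{SPrel}

\subsection{The spectral angle}

The \emph{spectral angle} of a unitary operator $U$ is, as in
\cite{MS}, the number
\begin{equation*}
\vartheta(U)=\max\{|\arg z|\mid z\in\spec(U)\}\in[0,\pi].
\end{equation*}
Let $\angle(x,y)=\arccos\re\langle x,y\rangle$ denote the geodesic
distance between unit vectors. By the spectral theorem,
\begin{equation}\label{angle}
\|I-U\|=2\sin\frac{\vartheta(U)}2,\qquad
\vartheta(U)=\sup_{\|x\|=1}\angle(x,Ux).
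\end{equation}
The triangle inequality for $\angle$ therefore gives
\begin{equation}\label{triangle}
\vartheta(U_1U_2)\le\vartheta(U_1)+\vartheta(U_2).
\end{equation}
The closure of $\Num(U)$ is the convex hull of $\spec(U)$. Hence for
$\theta<\pi/2$
\begin{equation}\label{equiv}
\vartheta(U)\le\theta\iff\Num(U)\subset\cS_\theta\iff\Num(U)\subset\Sigma_\theta.
\end{equation}
If $P_1,P_2$ are orthogonal projections and $J_k=2P_k-I$, then
$2\|P_1-P_2\|=\|I-J_1J_2\|$. By \eqref{angle},
\begin{equation}\label{proj}
\|P_1-P_2\|=\sin\frac{\vartheta(J_1J_2)}2.
\end{equation}

\subsection{The polar factor}

The next lemma is the sector form of \cite[Theorem 4]{MS} for
invertible operators. We recall the argument, which is short in this
case.

\begin{lem}[Motovilov--Selin]\label{polar}
Let $T$ be an invertible operator with polar decomposition $T=U|T|$.
If $G$ is an operator such that $\Num(GT)$ and $\Num(G^*T^*)$ lie in
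$\Sigma_\theta$, then $\Num(GU)\subset\Sigma_\theta$.
\end{lem}

\begin{proof}
The functional calculus for $|T|$ gives the norm convergent integral
\begin{equation*}
U=\frac2\pi\int_0^\infty T(T^*T+\eta^2)^{-1}\,d\eta.
\end{equation*}
Fix $x$ and $\eta$, and put $y=(T^*T+\eta^2)^{-1}x$ and $z=Ty$. Then
$x=\eta^2y+T^*z$, whence
\begin{equation*}
\langle x,GT(T^*T+\eta^2)^{-1}x\rangle
=\eta^2\langle y,GTy\rangle+\overline{\langle z,G^*T^*z\rangle}.
\end{equation*}
The set $\Sigma_\theta$ is a closed convex cone that is symmetric
about the real axis. It therefore contains the right-hand side, and
also its integral over $\eta$.
\end{proof}

\begin{cor}\label{polarcor}
$(a)$ If $T=U|T|$ is invertible and $\Num(T)\subset\Sigma_\theta$,
then $\vartheta(U)\le\theta$.

$(b)$ Let $\cN$ be a von Neumann algebra and $y$ a unitary operator
with $\dist(y,\cN)\le\sin\beta$, where $0\le\beta<\pi/2$. Then there
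is a unitary $u\in\cN$ with $\vartheta(y^*u)\le\beta$.
\end{cor}

\begin{proof}
Part $(a)$ is Lemma \ref{polar} with $G=I$, combined with
\eqref{equiv}. For $(b)$, weak compactness provides $x\in\cN$ with
$\|y^*x-I\|\le\sin\beta$. Then $x$ is invertible, its polar factor
$u$ belongs to $\cN$, and $\Num(y^*x)\subset\Sigma_\beta$. Apply
$(a)$ to the polar decomposition $y^*x=(y^*u)|x|$.
\end{proof}

\subsection{Isometries and their ranges}

\begin{lem}\label{iso}
Let $V\colon\fH\to\fK$ be an isometry, $P=VV^*$, and
$0\le\theta<\pi/2$.

$(a)$ If $V_1\colon\fH\to\fK$ is an isometry with
$\re V^*V_1\ge\cos\theta$, then $\|P-V_1V_1^*\|\le\sin\theta$.

$(b)$ If $P'$ is an orthogonal projection with
$\|P-P'\|\le\sin\theta$, then the operator $C=(V^*P'V)^{1/2}$
satisfies $C\ge\cos\theta$. The operator $W=P'VC^{-1}$ is an isometry
with $WW^*=P'$ and $W^*V=C$.
\end{lem}

\begin{proof}
$(a)$ Put $P_1=V_1V_1^*$. For a unit vector $x$ we have
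$\|PV_1x\|\ge\re\langle Vx,V_1x\rangle\ge\cos\theta$. Thus
$\|(I-P)P_1\|\le\sin\theta$, and by symmetry
$\|(I-P_1)P\|\le\sin\theta$. The norm $\|P-P_1\|$ is the larger of
these two numbers.

$(b)$ For a unit vector $x$,
\begin{equation*}
\|Cx\|^2=1-\|(I-P')Vx\|^2\ge\cos^2\theta.
\end{equation*}
The identities $W^*W=I$ and $W^*V=C$ are immediate. If $y\in\Ran P'$
is orthogonal to $\Ran W$, then $Py=0$. So
$\|y\|=\|(P'-P)y\|\le\|y\|\sin\theta$, and $y=0$.
\end{proof}

In geometric terms, $W$ is $V$ followed by the direct rotation
\cite{Davis} from $\Ran P$ to $\Ran P'$.

\section{The mean of an orbit of involutions}\label{SMean}

Let $\Gamma$ be amenable and fix a right-invariant mean $\mean$ on
$\ell^\infty(\Gamma)$. The mean $\mean_gX_g$ of a bounded family of
operators is defined through its matrix elements. If a closed convex
set contains every $\Num(X_g)$, then it contains $\Num(\mean_gX_g)$.
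An operator that commutes with every $X_g$ commutes with the mean.

\begin{proof}[Proof of Theorem \ref{Th4}]
Write $\gamma=\sin\theta$ with $0\le\theta<\pi/4$, and put
\begin{equation*}
J_0=2P_0-I,\qquad J_g=\pi(g)^*(2P-I)\pi(g),\qquad T=\mean_gJ_g=2Q-I.
\end{equation*}
The operator $T$ is self-adjoint. Since $\pi(k)^*J_g\pi(k)=J_{gk}$,
it commutes with $\pi(\Gamma)$.

By \eqref{proj} we have $\vartheta(J_0J_g)\le2\theta<\pi/2$, so
$\Num(J_0J_g)\subset\cS_{2\theta}$ by \eqref{equiv}. Taking the mean
gives
\begin{equation*}
\Num(J_0T)\subset\cS_{2\theta}\subset\Sigma_{2\theta}.
\end{equation*}
In particular $\re J_0T\ge\cos2\theta>0$. Hence $T$ is invertible,
that is, $1/2\notin\spec(Q)$.

The polar factor of $T$ is the involution $J'=2P'-I$, and it commutes
with $\pi(\Gamma)$. Lemma \ref{polar} with $G=J_0$ shows that
$\Num(J_0J')\subset\Sigma_{2\theta}$. Thus
$\vartheta(J_0J')\le2\theta$, and \eqref{proj} yields
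$\|P'-P_0\|\le\sin\theta$.
\end{proof}

We shall apply Theorem \ref{Th4} to the following standard dilation.
Given $\fH$, equip the bounded functions $f\colon\Gamma\to\fH$ with
the semidefinite inner product $\mean_h\langle f_1(h),f_2(h)\rangle$.
Let $\fK$ be the Hilbert space obtained by factoring out null vectors
and completing. The formula
\begin{equation*}
(\pi(g)f)(h)=f(hg)
\end{equation*}
defines a unitary representation of $\Gamma$ on $\fK$. Any map $\phi$
from $\Gamma$ to the unitary operators on $\fH$ defines an isometry
\begin{equation}\label{Vphi}
V\colon\fH\to\fK,\qquad (Vx)(h)=\phi(h)x.
\end{equation}
A unitary operator $b$ on $\fH$ induces the unitary operator
$(\hat bf)(h)=bf(h)$ on $\fK$, which commutes with $\pi(\Gamma)$.

\begin{lem}\label{comm}
Let $V$ be given by \eqref{Vphi} and put $P=VV^*$. Assume that the
hypothesis of Theorem \ref{Th4} holds for some $P_0$, and let $P'$ be
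the projection it provides. If a unitary operator $b$ commutes with
$\phi(\Gamma)$, then $\hat bV=Vb$ and $\hat bP'=P'\hat b$.
Consequently,
\begin{equation}\label{inalg}
V^*\pi(g)P'V\in\phi(\Gamma)''\quad\text{for all }g\in\Gamma.
\end{equation}
\end{lem}

\begin{proof}
The identity $\hat bV=Vb$ is clear. It implies that $\hat b$ commutes
with $P$. Then $\hat b$ commutes with each $\pi(g)^*P\pi(g)$, with
their mean $Q$, and with $P'$. So $b$ commutes with $V^*\pi(g)P'V$.
The commutant $\phi(\Gamma)'$ is spanned by its unitary elements, and
\eqref{inalg} follows.
\end{proof}

\section{The optimal form of Kazhdan's theorem. Proof of Theorem 1}\label{SKaz}

\begin{proof}[Proof of the first assertion of Theorem \ref{Th1}]
Write $\eps=2\sin(\delta/2)$ with $0\le\delta<\pi/4$, so that
$\cos\delta=1-\eps^2/2$. Let $V$ be the isometry \eqref{Vphi} and
$P=VV^*$. The vector $\pi(g)Vx-V\phi(g)x$ is represented by the
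function $h\mapsto(\phi(hg)-\phi(h)\phi(g))x$. Hence
\begin{equation}\label{inter}
\|\pi(g)V-V\phi(g)\|\le\eps.
\end{equation}
Both $\pi(g)V$ and $V\phi(g)$ are isometries, so \eqref{inter} means
that
\begin{equation*}
\re\,(V\phi(g))^*\pi(g)V\ge\cos\delta.
\end{equation*}
Their range projections are $\pi(g)P\pi(g)^*$ and $P$. By Lemma
\ref{iso}$(a)$,
\begin{equation*}
\|\pi(g)P\pi(g)^*-P\|\le\sin\delta<\frac1{\sqrt2}\quad\text{for all }g\in\Gamma.
\end{equation*}
Theorem \ref{Th4} with $P_0=P$ gives a projection $P'$ that commutes
with $\pi(\Gamma)$ and satisfies $\|P'-P\|\le\sin\delta$.

Let $C\ge\cos\delta$ and $W$ be as in Lemma \ref{iso}$(b)$. The range
of $W$ reduces $\pi$. Therefore
\begin{equation*}
\rho(g)=W^*\pi(g)W=C^{-1}\bigl(V^*\pi(g)P'V\bigr)C^{-1}
\end{equation*}
is a unitary representation on $\fH$, and $W^*\pi(g)=\rho(g)W^*$. By
\eqref{inalg}, both $C$ and $\rho(g)$ belong to $\phi(\Gamma)''$.

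It remains to estimate $Y=\rho(g)-\phi(g)$. Multiplying the operator
in \eqref{inter} by $W^*$, we see that
\begin{equation*}
\Delta=\rho(g)C-C\phi(g)\quad\text{satisfies}\quad\|\Delta\|\le\eps.
\end{equation*}
Since $\rho(g)$ and $\phi(g)$ are unitary,
$\phi(g)\Delta^*\rho(g)=\phi(g)C-C\rho(g)$. Thus
\begin{equation*}
CY+YC=Z,\qquad Z=\Delta-\phi(g)\Delta^*\rho(g),\qquad\|Z\|\le2\eps.
\end{equation*}
This gives $Y=\int_0^\infty e^{-sC}Ze^{-sC}\,ds$, and hence
$\|Y\|\le\eps/\cos\delta$, which is \eqref{main}.
\end{proof}

\begin{rem}
If $\Gamma$ is a compact group and $\phi$ is strongly continuous, the
same proof works with the Haar integral in place of $\mean$ and
$\fK=L^2(\Gamma;\fH)$. The representation $\rho$ is then strongly
continuous.
\end{rem}

We turn to the optimality of $\eps_*$. Both examples required for
Theorem \ref{Th1} have the following structure.

\begin{hypo}\label{Hyp}
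The operators $J_1,J_2,\dots$ form a finite or infinite family of at
least two involutions on a Hilbert space $\fK$, with
\begin{equation*}
J_iJ_j+J_jJ_i=2tI\quad\text{for }i\ne j,
\end{equation*}
where $-1/3\le t\le0$. An amenable group $\Gamma$ of unitary
operators on $\fK$ permutes this family by conjugation:
$gJ_ig^{-1}=J_{g(i)}$.
\end{hypo}

Under this hypothesis no $J_i$ equals $\pm I$. Put $P_i=(I+J_i)/2$
and $\fH=\Ran P_1$, and define
\begin{equation*}
U_{ii}=I,\qquad U_{ij}=\frac{I+J_iJ_j}{\sqrt{2+2t}}\quad(i\ne j).
\end{equation*}
These are the direct rotations between the involutions. They are
unitary and satisfy
\begin{equation*}
U_{ij}^*=U_{ji},\qquad J_iU_{ij}=U_{ij}J_j,\qquad gU_{ij}g^{-1}=U_{g(i)g(j)}.
\end{equation*}
Moreover,
\begin{equation}\label{UP}
U_{ij}P_j=\frac{2P_iP_j}{\sqrt{2+2t}}\quad(i\ne j).
\end{equation}
Since $g$ maps $\fH$ onto $\Ran P_{g(1)}$, the formula
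\begin{equation}\label{phiex}
\phi(g)=U_{1\,g(1)}\,g\big|_{\fH}
\end{equation}
defines a unitary operator on $\fH$.

\begin{lem}\label{holonomy}
Assume Hypothesis \ref{Hyp}. Then \eqref{phiex} is an
$\eps(t)$-representation, where
\begin{equation*}
\eps(t)^2=2-\sqrt2\,\frac{1+3t}{(1+t)^{3/2}}.
\end{equation*}
If $\Gamma$ acts irreducibly on $\fK$, then $D(\phi)\ge\sqrt2$.
\end{lem}

\begin{proof}
For $g,h\in\Gamma$ put $j=g(1)$ and $k=g(h(1))$. Then
\begin{equation*}
H:=\phi(g)\phi(h)\phi(gh)^{-1}=U_{1j}U_{jk}U_{k1}\big|_{\fH}.
\end{equation*}
If two of the indices $1,j,k$ coincide, then $H=I$. Otherwise
\eqref{UP} gives
\begin{equation*}
H=\frac{2}{(2+2t)^{3/2}}\,P_1(I+J_j)(I+J_k)\big|_{\fH}.
\end{equation*}
The anticommutation relations imply $P_1J_jP_1=P_1J_kP_1=tP_1$ and
$\re J_jJ_k=tI$. Hence $\re H=2(1+3t)(2+2t)^{-3/2}I$. Since $H$ is
unitary, $\|H-I\|^2=\|2I-2\re H\|=\eps(t)^2$.

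Now let $\Gamma$ be irreducible, and suppose that a representation
$\rho$ satisfies $\sup_g\|\rho(g)-\phi(g)\|<\sqrt2$. Then
$\re\phi(g)^*\rho(g)\ge c$ for some $c>0$ and all $g$. Let
$\iota\colon\fH\to\fK$ be the inclusion and put
\begin{equation*}
X=\mean_g\,g^{-1}\iota\,\rho(g).
\end{equation*}
Right invariance gives $gX=X\rho(g)$ for all $g$. By \eqref{UP} we
have $\iota^*g\iota=\kappa_g\phi(g)$, where $\kappa_g$ is either $1$
or $\sqrt{(1+t)/2}$. Therefore $\re\iota^*X\ge c\sqrt{(1+t)/2}>0$, so
$\iota^*X$ is injective.

The nonzero operator $XX^*$ commutes with $\Gamma$ and is thus a
positive scalar. Hence $X$ maps onto $\fK$. It follows that $\iota^*$
is injective, which contradicts $J_1\ne I$.
\end{proof}

\begin{ex}\label{exinf}
Let $\fK$ be the fermionic Fock space with annihilation operators
$a_1,a_2,\dots$. Let $E_1$ be the parity operator, and put
\begin{equation*}
E_{2k}=a_k+a_k^*,\qquad E_{2k+1}=i(a_k-a_k^*)\qquad(k\ge1).
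\end{equation*}
These involutions anticommute pairwise.

The products $E_iE_j$ form an irreducible set. Indeed, an operator
commuting with all of them commutes with every $a_k^*a_k$, and hence
with $E_1$. It then commutes with every $E_j=E_1(E_1E_j)$, so it is a
scalar.

For a finitely supported real sequence $v$ put $c(v)=\sum v_iE_i$, so
that $c(v)^2=|v|^2I$. Call the vectors $(e_i-e_j)/\sqrt2$, $i\ne j$,
\emph{roots}. For a root $r$ one has
\begin{equation}\label{refl}
c(r)c(v)c(r)=-c\bigl(v-2\langle r,v\rangle r\bigr),
\end{equation}
and the reflection on the right transposes two coordinates.

Let $\Gamma$ be generated by the products $c(r)c(r')$ of two roots.
The roots supported in the first $N$ coordinates yield a homomorphic
image of the preimage of the alternating group $A_N$ in
$\mathrm{Spin}(N)$. So $\Gamma$ is locally finite. By \eqref{refl},
Hypothesis \ref{Hyp} holds with $J_i=E_i$ and $t=0$.

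The linear span of the roots is dense in $\ell^2$. Hence the closed
span of $\Gamma$ contains all $E_iE_j$, and $\Gamma$ is irreducible.
Since $\eps(0)=\eps_*$, Lemma \ref{holonomy} gives an
$\eps_*$-representation with $D(\phi)\ge\sqrt2$.
\end{ex}

\begin{ex}\label{exfin}
Let $N=2m+2\ge8$, and let $\mathcal E\subset\mathbb R^N$ be the
hyperplane of vectors with coordinate sum zero. On the Fock space
$\fK=\mathbb C^{2^m}$ of $m$ modes we have the $2m+1$ anticommuting
involutions $E_1,\dots,E_{2m+1}$. Assigning them to an orthonormal
basis of $\mathcal E$ gives a linear map $c$ from $\mathcal E$ to the
Hermitian matrices with $c(v)^2=|v|^2I$.

Let $\Gamma$ be generated by the products $c(r)c(r')$ of two roots in
$\mathcal E$. It is the image of the Schur double cover
$\widetilde A_N\subset\mathrm{Spin}(\mathcal E)$ of $A_N$, and the
central element of order two is mapped to $-I$. The unit vectors
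\begin{equation*}
v_i=\sqrt{\frac N{N-1}}\Bigl(e_i-\frac1N(e_1+\dots+e_N)\Bigr),\qquad 1\le i\le N,
\end{equation*}
are the vertices of a regular simplex. By \eqref{refl}, Hypothesis
\ref{Hyp} holds with $J_i=c(v_i)$ and $t=-1/(N-1)$. The map
\eqref{phiex} acts on a space $\fH$ with $0<\dim\fH<2^m$, and
$\phi(-I)=-I$.

We use a classical theorem of Schur \cite{Schur} (see also
\cite{HH}): for even $N\ge8$, every nonzero representation of
$\widetilde A_N$ in which the central element acts as $-1$ has
dimension at least $2^{N/2-1}=2^m$.

Let $\rho$ be any representation of $\Gamma$ on $\fH$. The eigenspace
of $\rho(-I)$ for the eigenvalue $-1$ is invariant, so by Schur's
theorem it is zero. Hence $\rho(-I)=I$ and
$\|\rho(-I)-\phi(-I)\|=2$. Thus $D(\phi)=2$, while the defect
$\eps\bigl(-1/(N-1)\bigr)$ tends to $\eps_*$ as $N\to\infty$.
\end{ex}

\begin{ex}\label{exZ}
Let $\Gamma=\mathbb Z$ and $\phi(k)=e^{i\delta\sign k}$, where
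$0\le\delta\le\pi$. This is an $\eps$-representation with
$\eps=|1-e^{i\delta}|$. Every character of $\mathbb Z$ takes values
arbitrarily close to $1$ on the positive integers. Hence
$D(\phi)\ge\eps$.
\end{ex}

\begin{rem}
The examples have the following consequences.
\begin{itemize}
\item[$(i)$] Examples \ref{exinf} and \ref{exfin} prove the second
assertion of Theorem \ref{Th1} and so complete its proof. In both of
them $\phi(I)=I$ and $\phi(g^{-1})=\phi(g)^{-1}$, so these
normalizations would not raise the threshold.
\item[$(ii)$] By Example \ref{exZ} and \eqref{main},
\begin{equation*}
\eps\le F(\eps)\le\frac{\eps}{1-\eps^2/2}\quad\text{for }0\le\eps<\eps_*.
\end{equation*}
\item[$(iii)$] The constant $1/\sqrt2$ in Theorem \ref{Th4} is
optimal. In Example \ref{exinf} one has
$\|g^*P_1g-P_1\|\le1/\sqrt2$ for all $g$, while the only invariant
projections are $0$ and $I$.
\end{itemize}
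\end{rem}

\section{Proof of Theorem 2}\label{SNear}

In this section the orbit of $P$ is compared with an invariant
projection $P_0$. That projection has no relation to $\cN$, but
Theorem \ref{Th4} builds $P'$ from $P$ alone.

\begin{proof}[Proof of the first assertion of Theorem \ref{Th2}]
Write $\gamma=\sin\beta$ with $0\le\beta<\pi/4$. By Corollary
\ref{polarcor}$(b)$, for each $g\in\Gamma$ we can choose a unitary
$\phi(g)\in\cN$ with $\vartheta(g^*\phi(g))\le\beta$. Let $V$ and
$V_0$ be the isometries \eqref{Vphi} associated with $\phi$ and with
the identity map $g\mapsto g$. Put $P=VV^*$ and $P_0=V_0V_0^*$.

We have $\pi(g)V_0=V_0g$, so $P_0$ commutes with $\pi(\Gamma)$.
Further,
\begin{equation}\label{VV0}
\re V_0^*V=\mean_h\re h^*\phi(h)\ge\cos\beta.
\end{equation}
Lemma \ref{iso}$(a)$ gives $\|P-P_0\|\le\gamma$. Hence
$\|\pi(g)^*P\pi(g)-P_0\|\le\gamma$ for all $g$, and Theorem \ref{Th4}
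provides an invariant projection $P'$ with $\|P'-P_0\|\le\gamma$.

Apply Lemma \ref{iso}$(b)$ to $V_0$ and $P'$. This gives
\begin{equation*}
C_0=(V_0^*P'V_0)^{1/2}\ge\cos\beta,\qquad W_0=P'V_0C_0^{-1}.
\end{equation*}
The operator $C_0$ commutes with $\Gamma$, and therefore
$\pi(g)W_0=W_0g$.

For a unit vector $x$, the identity $W_0^*V_0=C_0$ shows that
$\angle(W_0x,V_0x)\le\beta$, and \eqref{VV0} shows that
$\angle(V_0x,Vx)\le\beta$. Thus $\angle(W_0x,Vx)\le2\beta$. The
contraction
\begin{equation*}
S=V^*W_0
\end{equation*}
consequently satisfies $\Num(S)\subset\cS_{2\beta}$. In particular it
is invertible. Let $w$ be its polar factor, so that $S=w|S|=|S^*|w$.
By Corollary \ref{polarcor}$(a)$ and \eqref{angle},
\begin{equation}\label{wangle}
\vartheta(w)\le2\beta,\qquad\|w-I\|\le2\sin\beta=2\gamma.
\end{equation}

For $g\in\Gamma$, formula \eqref{inalg} gives
\begin{equation*}
SgS^*=V^*\pi(g)P'V\in\phi(\Gamma)''\subset\cN.
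\end{equation*}
Taking $g=I$ we find $|S^*|\in\cN$. Hence
\begin{equation*}
wgw^*=|S^*|^{-1}SgS^*|S^*|^{-1}\in\cN\quad\text{for all }g\in\Gamma,
\end{equation*}
and so $w\cM w^*\subset\cN$.

Finally, let $b\in\cM'\cap\cN'$ be unitary. Then $\hat bV_0=V_0b$,
and by Lemma \ref{comm} also $\hat bV=Vb$ and $\hat bP'=P'\hat b$. So
$b$ commutes with $C_0$, with $S=V^*P'V_0C_0^{-1}$, and with $w$.
This proves that $w\in(\cM\cup\cN)''$.
\end{proof}

The \emph{Kadison--Kastler distance} $d(\cM,\cN)$ is the Hausdorff
distance between the unit balls of $\cM$ and $\cN$. Christensen
\cite{Ch80} showed that $\cM$ and $\cN$ are unitarily equivalent if
$\cM$ is injective and $d(\cM,\cN)<1/101$. When both are injective,
his bound is $1/8$.

\begin{cor}\label{KKcor}
Let $\cM$ be an injective von Neumann algebra with separable predual.
If $\cN$ is a von Neumann algebra on the same space with
\begin{equation*}
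\gamma=d(\cM,\cN)<\sin\frac\pi{10}=0.3090\ldots,
\end{equation*}
then $w\cM w^*=\cN$ for a unitary $w\in(\cM\cup\cN)''$ with
$\|w-I\|\le2\gamma$.
\end{cor}

\begin{proof}
Write $\gamma=\sin\beta$ with $0\le\beta<\pi/10$. By Remark
\ref{RemInj} the preceding proof applies. Let $w$ be the unitary it
constructs and put $\cM_1=w\cM w^*\subset\cN$.

Given a unitary $y\in\cN$, Corollary \ref{polarcor}$(b)$ provides a
unitary $u\in\cM$ with $\vartheta(u^*y)\le\beta$. For
$u_1=wuw^*\in\cM_1$ we have $u_1^*y=w\,(u^*w^*u)\,(u^*y)$. By
\eqref{triangle} and \eqref{wangle},
\begin{equation*}
\vartheta(u_1^*y)\le5\beta<\pi/2.
\end{equation*}
The spectral theorem then gives
$\|y-(\cos5\beta)u_1\|\le\sin5\beta$.

By the Russo--Dye theorem, the unit ball of $\cN$ is the closed convex
hull of its unitary elements. So the quotient map $\cN\to\cN/\cM_1$
has norm at most $\sin5\beta<1$. A quotient map onto a nonzero Banach
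space has norm one, and hence $\cN=\cM_1$.
\end{proof}

\begin{ex}\label{exnear}
Let $\Gamma$, $\fK$, and $J_1$ be as in Example \ref{exinf}. Then
$\cM=\Gamma''$ is the algebra of all bounded operators on $\fK$. Put
$\cN=\{J_1\}'$. For $g\in\Gamma$ the operator $(g+J_1gJ_1)/2$ belongs
to $\cN$, and
\begin{equation*}
\Bigl\|g-\frac{g+J_1gJ_1}2\Bigr\|=\frac12\|J_1-J_{g(1)}\|\le\frac1{\sqrt2}.
\end{equation*}
On the other hand, $w\cM w^*=\cM\not\subset\cN$ for every unitary $w$.
This proves the last assertion of Theorem \ref{Th2}.
\end{ex}

\begin{rem}
Two finer questions are not decided here.
\begin{itemize}
\item[$(i)$] We do not know whether $F(\eps)=\eps$ for $\eps<\eps_*$.
\item[$(ii)$] Example \ref{exnear} shows that $1/\sqrt2$ is optimal
under condition \eqref{near}, which involves only a generating group.
Under the stronger condition $\cM\subset_\gamma\cN$ of Remark
\ref{RemInj}, we have shown only that the best constant lies between
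$1/\sqrt2$ and $1$. We do not claim that the constant in Corollary
\ref{KKcor} is optimal.
\end{itemize}
\end{rem}

\end{document}
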